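\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage[margin = 1.3in]{geometry}
\usepackage[hyperindex,breaklinks]{hyperref}

\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{rema}[prop]{Remark}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Div}{div}

\title[entire graphs of mean curvature type]{Entire graphs of mean curvature type \\ in $\bR^{n+1}$, $n\le 7$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we show that an entire graph in $\bR^{n+1}$, $n\le 7$, is a hyperplane if its mean curvature is pointwise small compared with its second fundamental form. No variational structure, stability or growth condition is assumed. This gives a Bernstein theorem, in the optimal range of dimensions, for equations of mean curvature type with ellipticity ratio close to one. In all dimensions we obtain Euclidean volume growth under the sharp pinching condition, and a Liouville theorem for every ellipticity ratio.
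\end{abstract}
\maketitle

\section{Introduction}
An entire minimal graph in $\bR^{n+1}$ is a hyperplane when $n\le 7$, by the work of Bernstein \cite{Ber}, Fleming \cite{Fle}, De Giorgi \cite{DG}, Almgren \cite{Alm} and Simons \cite{Sims}. Bombieri-De Giorgi-Giusti \cite{BDG} found counterexamples for $n\ge 8$. For graphs that are critical for a parametric elliptic integral $\int F(\nu)$, flatness is due to Jenkins \cite{Jen} for $n=2$ and to Simon \cite{Sim2} for $n=3$, while Mooney-Yang \cite{MY} showed that it can fail for $n\ge 4$. Simon \cite{Sim2} also proved flatness for $n\le 7$ when $F$ is $C^3$-close to the area integrand. Recently Chen-Lan \cite{CL26} weakened this to $C^2$-closeness.

In two variables, the Bernstein property does not depend on a variational principle. For $u\in C^2(\Omega)$, $\Omega\subset\bR^n$, put $W=\sqrt{1+|Du|^2}$ and $g^{ij}=\delta_{ij}-u_iu_j/W^2$. We say that $u$ solves an equation of \emph{mean curvature type}, with ellipticity ratio $\Lambda$, if
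\begin{align}\label{mct}
a^{ij}(x)u_{ij}=0,\qquad g^{ij}\xi_i\xi_j\le a^{ij}(x)\xi_i\xi_j\le\Lambda g^{ij}\xi_i\xi_j\quad\text{for all }\xi\in\bR^n .
\end{align}
No continuity is required of the coefficients, so they may depend on $u$ and its derivatives in any way. The study of such equations goes back to Finn \cite{Finn}, and Simon proved the following.

\begin{theo}[\cite{Sim1}]\label{simon}
Let $n=2$. Every entire solution of \eqref{mct} is affine.
\end{theo}

Simon deduced this from an interior H\"older estimate for the unit normal, and he also obtained a gradient estimate and a Harnack inequality; see \cite[Chapter 16]{GT}. His proof uses the quasiconformality of the Gauss map and is two-dimensional. To our knowledge it has remained open whether Theorem \ref{simon} holds for any $n\ge 3$ and any $\Lambda>1$. We answer this question.

Our starting point is an observation of Li-Xia \cite{LX}, made in their extension of Chodosh-Li's anisotropic stable Bernstein theorem \cite{CLa} to $\bR^5$ and $\bR^6$. They noticed that the $\mu$-bubble proof of Euclidean volume growth survives when $H=0$ is relaxed to the pointwise pinching
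\begin{align}\label{pinch}
H^2\le\delta^2|A|^2
\end{align}
with $\delta$ small, where $H$ is the mean curvature and $A$ is the second fundamental form. Solutions of \eqref{mct} satisfy \eqref{pinch}, with $\delta\to0$ as $\Lambda\to1$. We show that for entire graphs this inequality is enough by itself.

\begin{theo}\label{main}
Let $2\le n\le 7$ and $\alpha\in(0,1)$. There are $\delta>0$ and $C$, depending only on $n$ and $\alpha$, with the following property. If the graph $M$ of $u\in C^2(B^n_R)$ satisfies
\begin{align}\label{pinchK}
|H|\le\delta|A|+K
\end{align}
for a constant $K\ge0$, then its upward unit normal satisfies
\begin{align}\label{holder}
|\nu(p)-\nu(p')|\le C\big((R^{-1}+K)\,|p-p'|\big)^{\alpha}
\end{align}
for all $p,p'\in M$ lying over $B^n_{R/2}$. In particular, an entire graph satisfying \eqref{pinch} is a hyperplane.
\end{theo}

\begin{coro}\label{cor}
For $2\le n\le7$ there is $\epsilon_n>0$ such that every entire solution of \eqref{mct} with $\Lambda\le1+\epsilon_n$ is affine.
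\end{coro}

The corollary contains the theorem of Chen-Lan. It also applies to all quasilinear equations $a^{ij}(x,u,Du)u_{ij}=0$ in this ellipticity range. A further case is that of Weingarten equations $f(\kappa_1,\dots,\kappa_n)=0$ with $f(0)=0$ and $1\le\partial_if\le1+\epsilon_n$, with no concavity assumption on $f$. The range $n\le7$ is optimal by \cite{BDG}, and for $n\ge4$ some bound on $\Lambda$ is necessary by \cite{MY}. Our constants $\delta$ and $\epsilon_n$ come from a compactness argument and are not explicit.

As in \cite{LX}, flatness is reached through Euclidean volume growth. This step works in every dimension and with the best possible constant.

\begin{theo}\label{volume}
Let $n\ge2$ and $\delta<1$. If an entire graph $M\subset\bR^{n+1}$ satisfies \eqref{pinch}, then
$$\Vol(M\cap B_R(p))\le C(n,\delta)R^n$$
for every ball $B_R(p)\subset\bR^{n+1}$. The statement is false for $\delta=1$.
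\end{theo}

The vertical translates of an entire graph foliate $\bR^{n+1}$. The rigidity extends to arbitrary foliations, whose leaves need not be proper. Minimal foliations of $\bR^{n+1}$ were studied by Solomon \cite{Sol}.

\begin{theo}\label{foliation}
For $2\le n\le6$ there is $\delta>0$ such that every $C^2$ foliation of $\bR^{n+1}$ by hypersurfaces satisfying \eqref{pinch} consists of parallel hyperplanes.
\end{theo}

Our last result needs no restriction on the dimension or the ellipticity ratio.

\begin{theo}\label{harnack}
Let $n\ge2$ and $\Lambda\ge1$. There are $c_0>0$ and $C$, depending only on $n$ and $\Lambda$, such that every positive solution of \eqref{mct} in $B^n_R$ with $u(0)\le c_0R$ satisfies
$$\sup_{B^n_{R/16}}u\le Cu(0).$$
Consequently, an entire solution of \eqref{mct} that is bounded on one side by an affine function is affine.
\end{theo}

For minimal graphs the last assertion is due to Bombieri-De Giorgi-Miranda \cite{BDM}. For a related half-space theorem in the anisotropic setting, see Du-Mooney-Yang-Zhu \cite{DMYZ}.

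Let us describe the method. The argument of \cite{LX} combines \eqref{pinch} with a stability inequality. In our setting there is no functional to be minimized, the graph can be unstable, and there is no interior gradient estimate (Remark \ref{examples}). The first step is to replace stability by an identity which is integrated over all the vertical translates of the graph at once. Its leading term is $|A|^2-H^2$, so it is coercive under \eqref{pinch} whenever $\delta<1$. Integral formulas of this kind are classical \cite{Rei, BLR}. They were applied to graphs of negative scalar curvature by Elbert \cite{Elb}, and their linear counterpart is the Miranda-Talenti inequality \cite{Tal}. The next step is to deduce that the normal field is a calibration up to an error of size $\delta$, at every point and every scale. This yields Theorem \ref{volume}, and shows that limits as $\delta\to0$ minimize perimeter. The last step is a blow-up argument based on the Cordes-Nirenberg estimate.

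For Theorem \ref{foliation} the calibration does not bound the volume of a leaf. There we use the stable Bernstein theorem \cite{dCP,FCS,Pog,CLs,CLMS,Maz,HLW}, whose case $n=6$ is the recent preprint of Hong-Li-Wang \cite{HLW}. Theorem \ref{harnack} is proved separately, by sliding paraboloids and spheres in the manner of Savin \cite{Sav}.

\section{Preliminaries}

We write $B_r(p)$ for balls in $\bR^{n+1}$ and $B^n_r(x)$ for balls in $\bR^n$, and omit the center when it is the origin. Let $M$ be the graph of $u\in C^2(\Omega)$ and let $E=\{x_{n+1}<u(x)\}$. We regard
$$\nu=\frac{(-Du,1)}{W}$$
as a $C^1$ vector field on $\Omega\times\bR$. It is normal to all vertical translates of $M$, and along $M$ it points out of $E$. We set $A=D\nu|_{\nu^\perp}$. Thus $H=\Div\nu$, and the principal curvatures $\kappa_i$ are the eigenvalues of $-D(Du/W)$. In a principal frame, \eqref{mct} reads
\begin{align}\label{principal}
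\sum_{i=1}^na_i\kappa_i=0,\qquad1\le a_i\le\Lambda .
\end{align}

The first lemma is a variant of the pinching lemma of \cite{LX}.

\begin{lemm}\label{pinching}
If $u$ solves \eqref{mct}, then \eqref{pinch} holds with $\delta=\sqrt n\,\frac{\Lambda-1}{\Lambda+1}$.
\end{lemm}
\begin{proof}
By \eqref{principal}, $H=\sum_i\big(1-\frac{2a_i}{\Lambda+1}\big)\kappa_i$. Each coefficient has absolute value at most $\frac{\Lambda-1}{\Lambda+1}$, and the Cauchy-Schwarz inequality gives the claim.
\end{proof}

For graphs of small slope we have the Cordes-Nirenberg estimate \cite{Cor}. We include the short proof.

\begin{lemm}\label{CN}
Let $\alpha\in(0,1)$ and $q=n/(1-\alpha)$. There are $\theta\in(0,\frac1{10})$ and $C$, depending only on $n$ and $\alpha$, such that the following holds. If $f\in C^2(B^n_r)$, $|Df|\le2\theta$, and the graph of $f$ satisfies \eqref{pinchK} with $\delta\le\theta$, then
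$$\|D^2f\|_{L^q(B^n_{r/2})}+[Df]_{C^\alpha(B^n_{r/2})}\le C(1+Kr)r^{-\alpha}.$$
\end{lemm}
\begin{proof}
We may assume $r=1$ and $f(0)=0$. Since $WH=-g^{ij}f_{ij}$ and $W|A|\le|D^2f|$,
$$|\Delta f|\le W|H|+|Df|^2|D^2f|\le2\theta|D^2f|+2K.$$
Let $\eta\in C^\infty_0(B_1^n)$ be a cutoff equal to $1$ on $B^n_{1/2}$. The Calder\'on-Zygmund inequality for $\eta f$, together with $|f|,|Df|\le1$, gives
$$\|\eta D^2f\|_{L^q}\le C\theta\|\eta D^2f\|_{L^q}+C(1+K).$$
We choose $\theta$ so that the first term on the right can be absorbed, and apply Morrey's inequality.
\end{proof}

The restriction $n\le7$ enters only through the following form of the theorem of De Giorgi and Simons. The facts on perimeter minimizers used in its proof can be found in \cite{Giu}.

\begin{prop}[\cite{DG,Sims}]\label{DGS}
Let $n\le7$. Suppose that $E\subset\bR^{n+1}$ locally minimizes perimeter and $\partial_{n+1}\chi_E\le0$ in the sense of distributions. Then $E$ is empty, the whole space, or a half-space.
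\end{prop}
\begin{proof}
Suppose $\partial E\neq\emptyset$, and let $\mathcal C$ be a tangent cone of $E$ at infinity. It is a nontrivial minimizing cone with $\partial_{n+1}\chi_{\mathcal C}\le0$. By the monotonicity formula it suffices to show that $\mathcal C$ is a half-space. For $n\le6$ this is Simons' theorem.

For $n=7$, the link $\Gamma\subset\bS^7$ of $\partial\mathcal C$ is a smooth closed embedded minimal hypersurface, hence connected. The function $w=\nu_{8}\ge0$ is a Jacobi field of degree zero on $\partial\mathcal C$, so $\Delta_\Gamma w+|A|^2w=0$. Thus either $w>0$ or $w\equiv0$. In the first case, integration over $\Gamma$ gives $A\equiv0$. In the second case $\mathcal C$ is invariant under vertical translations, so $\partial\mathcal C$ is smooth at the origin as well. In both cases $\mathcal C$ is a half-space.
\end{proof}

\section{Volume growth of pinched graphs in $\bR^{n+1}$}

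In this section $\nu$ is a $C^1$ unit vector field on an open set $U\subset\bR^{n+1}$, normal to a foliation. We denote by $A$ and $H$ the curvatures of the leaves, regarded as functions on $U$. Integrals over subsets of $\bR^{n+1}$ with nonempty interior are taken with respect to Lebesgue measure.

\begin{lemm}\label{identity}
For every $\varphi\in C^2_0(U)$,
\begin{align}\label{id}
\int_U(|A|^2-H^2)\varphi=\int_U\big(2H\,\nu\cdot D\varphi+D^2\varphi(\nu,\nu)\big).
\end{align}
\end{lemm}
\begin{proof}
For a smooth vector field $X$ we have
$$\Div\big(D_XX-(\Div X)X\big)=\tr\big((DX)^2\big)-(\Div X)^2$$
and
$$\int_UD_XX\cdot D\varphi=-\int_U\big((\Div X)\,X\cdot D\varphi+D^2\varphi(X,X)\big).$$
Multiplying the first formula by $\varphi$, integrating by parts and using the second, we get
$$\int_U\Big(\tr\big((DX)^2\big)-(\Div X)^2\Big)\varphi=\int_U\big(2(\Div X)\,X\cdot D\varphi+D^2\varphi(X,X)\big).$$
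By approximation this holds for $X=\nu$. Since $|\nu|=1$, the image of $D\nu$ lies in $\nu^\perp$. With respect to the splitting $\nu^\perp\oplus\bR\nu$, the matrix $D\nu$ is therefore block triangular, with diagonal blocks $A$ and $0$. As $A$ is symmetric, $\tr((D\nu)^2)=|A|^2$ and $\Div\nu=H$.
\end{proof}

The derivative $D_\nu\nu$ is not controlled by the geometry of the leaves, and it is essential that it does not appear in \eqref{id}. The next estimate takes the place of the stability inequality.

\begin{prop}\label{mean}
Let $\delta\le\delta_0<1$. Suppose that $B_{2r}(p)\subset U$ and that the leaves satisfy \eqref{pinchK}. Then
\begin{align}
\int_{B_r(p)}|A|^2&\le C(r^{n-1}+K^2r^{n+1}),\label{A2}\\
\int_{B_r(p)}|\Div\nu|&\le C(\delta r^n+Kr^{n+1}),\label{divnu}
\end{align}
where $C$ depends only on $n$ and $\delta_0$.
\end{prop}
\begin{proof}
Take $\eta\in C_0^\infty(B_{2r}(p))$ with $0\le\eta\le1$, $\eta=1$ on $B_r(p)$, and $r|D\eta|+r^2|D^2\eta|\le C$. By \eqref{pinchK},
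$$H^2\le\frac{1+\delta_0^2}{2}|A|^2+CK^2\qquad\text{and}\qquad|H|\le|A|+K.$$
Lemma \ref{identity} with $\varphi=\eta^2$ now yields
$$\frac{1-\delta_0^2}{2}\int_U|A|^2\eta^2\le\frac Cr\int_U(|A|+K)\eta+Cr^{n-1}+CK^2r^{n+1}.$$
Young's inequality gives \eqref{A2}. By the Cauchy-Schwarz inequality, $\int_{B_r(p)}|A|\le C(r^n+Kr^{n+1})$, and \eqref{divnu} follows from \eqref{pinchK}.
\end{proof}

When $\nu$ is the normal field of a graph $M$ with subgraph $E$, the divergence theorem gives, for $\varphi\in C^1_0(\Omega\times\bR)$,
\begin{align}\label{calib}
\int_M\varphi=\int_E\big(\nu\cdot D\varphi+\varphi\Div\nu\big).
\end{align}

\begin{proof}[Proof of Theorem \ref{volume}]
In \eqref{calib} take $\varphi$ supported in $B_{2R}(p)$, with $0\le\varphi\le1$, $\varphi=1$ on $B_R(p)$ and $|D\varphi|\le2/R$. By \eqref{divnu} with $K=0$, the right-hand side is at most $CR^n$.

For $\delta=1$, consider $u=\sin(x_1^2)$. Its graph has at most one nonzero principal curvature, so $H^2=|A|^2$. Its volume in $B_R$ is at least $cR^{n+1}$ for large $R$.
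\end{proof}

\begin{rema}\label{examples}
Let $n\ge3$ and let $\delta>0$ be arbitrary. Two standard tools are unavailable under \eqref{pinch}.
\begin{itemize}
\item The graph need not be stable. Let $\Sigma\subset\bR^n$ be a compact unstable piece of a catenoid, with unit normal $N$, and choose $L$ so that $\Sigma\times[-L,L]$ is unstable. For small $\varepsilon>0$, the set $\{(y+\varepsilon zN(y),z):y\in\Sigma,\ |z|\le L\}$ is a graph. It converges smoothly to $\Sigma\times[-L,L]$ as $\varepsilon\to0$. On the limit $H=0$ and $|A|>0$, so for small $\varepsilon$ the graph satisfies \eqref{pinch} and violates the stability inequality.
\item There is no interior gradient estimate. For $\tau>0$, define $u_\tau$ by $u_\tau^3+\tau u_\tau=x_1-x_2x_3$. The graphs converge smoothly, as $\tau\to0$, to the hypersurface $x_1=x_2x_3+x_{n+1}^3$, which has $H=0$ and $|A|^2=2$ at the origin. Moreover $|u_\tau|^3\le|x_1-x_2x_3|$. Hence, for small $\tau$, the $u_\tau$ are uniformly bounded and satisfy \eqref{pinch} over a fixed small ball, while $|Du_\tau(0)|=1/\tau$.
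\end{itemize}
\end{rema}

We now identify the limits of graphs as $\delta\to0$.

\begin{prop}\label{compact}
Let $n\le7$. Let $M_i$ be graphs over $B^n_{L_i}$ satisfying $|H|\le\delta_i|A|+K_i$, where $L_i\to\infty$, $\delta_i\to0$ and $K_i\to0$. After passing to a subsequence, there is a unit vector $e$ such that
$$\int_{M_i\cap B_R}|\nu_i-e|^2\to0\qquad\text{for every }R>0.$$
\end{prop}
\begin{proof}
By \eqref{divnu}, $\Div\nu_i\to0$ in $L^1_{\rm loc}(\bR^{n+1})$. By \eqref{calib}, the subgraphs $E_i$ have locally uniformly bounded perimeter. Passing to a subsequence, $\chi_{E_i}\to\chi_E$ in $L^1_{\rm loc}$ and $\nu_i\to X$ weakly-$*$ in $L^\infty_{\rm loc}$, where $|X|\le1$ and $\Div X=0$.

Let $0\le\varphi\in C_0^\infty(\bR^{n+1})$. From \eqref{calib},
\begin{align}\label{lim1}
\int_{M_i}\varphi\to\int_EX\cdot D\varphi .
\end{align}
The mollifications of $X$ are divergence free and have length at most one. Hence every set $G$ of locally finite perimeter satisfies
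\begin{align}\label{lim2}
\int_GX\cdot D\varphi\le\int\varphi\,d|D\chi_G|.
\end{align}
Combining \eqref{lim1}, \eqref{lim2} for $G=E$, and the lower semicontinuity of perimeter, we obtain
\begin{align}\label{lim3}
\lim_{i\to\infty}\int_{M_i}\varphi=\int_EX\cdot D\varphi=\int\varphi\,d|D\chi_E|.
\end{align}
If $G\triangle E$ is compactly contained in the interior of $\{\varphi=1\}$, then $\int_GX\cdot D\varphi=\int_EX\cdot D\varphi$. So \eqref{lim2} and \eqref{lim3} show that $E$ locally minimizes perimeter. Also $\partial_{n+1}\chi_E\le0$, since this holds for each $E_i$.

By Proposition \ref{DGS}, $E$ is trivial or a half-space. Let $e$ be its outer normal in the second case, and any unit vector in the first. Then
$$\frac12\int_{M_i}\varphi|\nu_i-e|^2=\int_{M_i}\varphi-\int_{E_i}e\cdot D\varphi\to\int\varphi\,d|D\chi_E|-\int_Ee\cdot D\varphi=0.\qedhere$$
\end{proof}

\section{A blow-up argument and proof of Theorem \ref{main}}

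Fix $\alpha\in(0,1)$ and let $\theta$ be the constant of Lemma \ref{CN}. Let $M$ be a graph over a ball $\Omega$. For $p=(x,u(x))$, let $d(p)$ be the distance from $x$ to $\partial\Omega$, and define
$$\rho(p)=\sup\{r\in(0,d(p)]:\ |\nu-\nu(p)|\le\theta\text{ on }M\cap B_r(p)\}.$$

\begin{lemm}\label{sheet}
Suppose that $M$ satisfies \eqref{pinchK} with $\delta\le\theta$, and let $0<r\le\rho(p)$. Then
$$|\nu(p')-\nu(p)|\le C(1+Kr)\Big(\frac{|p'-p|}{r}\Big)^\alpha\qquad\text{for }p'\in M\cap B_{r/4}(p),$$
and $\Vol(M\cap B_s(p))\ge c(n)s^n$ for $s\le r/4$.
\end{lemm}
\begin{proof}
Consider a line with direction $\nu(p)$. Each time it meets $M\cap B_r(p)$, it crosses transversally from $E$ into the complement of $E$. Since the ball is convex, this happens at most once. Hence $M\cap B_r(p)$ is the graph of a function $f$ over an open subset of $T_pM$, with $f(0)=0$ and $|Df|\le2\theta$.

Along a radial segment of length at most $r/2$ from the origin, the graph of $f$ stays in $B_{3r/4}(p)$. As $M$ is closed in $B_r(p)$, the domain of $f$ contains the ball of radius $r/2$. The volume bound follows, and the H\"older bound follows from Lemma \ref{CN}.
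\end{proof}

\begin{prop}\label{scale}
Let $n\le7$. There are $\delta\in(0,\theta]$ and $c>0$, depending only on $n$ and $\alpha$, such that if the graph of $u\in C^2(\overline{B^n_1})$ satisfies $|H|\le\delta|A|+1$, then $\rho\ge cd$ on $M$.
\end{prop}
\begin{proof}
If not, there are graphs $M_i$ satisfying the inequality with $\delta_i\to0$ such that
$$Q_i:=\sup_{M_i}\frac d\rho\to\infty.$$
Each $Q_i$ is finite, because $\nu_i$ is Lipschitz on the closed ball. Choose $p_i\in M_i$ with $L_i:=d(p_i)/\rho(p_i)\ge Q_i/2$, and put $r_i=\rho(p_i)$. Then $L_i\to\infty$ and $r_i\to0$. For $p\in M_i$ with $|p-p_i|\le d(p_i)/2$,
$$\rho(p)\ge\frac{d(p)}{Q_i}\ge\frac{d(p_i)}{2Q_i}\ge\frac{r_i}{4}.$$

Replace $M_i$ by $r_i^{-1}(M_i-p_i)$. The new hypersurface contains the origin, is a graph over a domain containing $B^n_{L_i}$, and satisfies $|H|\le\delta_i|A|+r_i$. For large $i$ we have $\rho\ge\frac14$ on $M_i\cap B_2$. Since $\rho(0)=1$ and $d(0)>2$, there is $p_i'\in M_i\cap B_2$ with
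\begin{align}\label{tilt}
|\nu_i(p_i')-\nu_i(0)|>\theta .
\end{align}

By Proposition \ref{compact}, along a subsequence $\int_{M_i\cap B_3}|\nu_i-e|^2\to0$ for some unit vector $e$. Let $z_i$ be either $0$ or $p'_i$. Lemma \ref{sheet} with $r=\frac14$ gives, for every $s\le\frac1{16}$,
$$|\nu_i(z_i)-e|\le Cs^\alpha+C\Big(s^{-n}\int_{M_i\cap B_3}|\nu_i-e|^2\Big)^{1/2}.$$
Letting $i\to\infty$ and then $s\to0$, we find that both $\nu_i(0)$ and $\nu_i(p'_i)$ converge to $e$. This contradicts \eqref{tilt}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\delta$ be as in Proposition \ref{scale}, let $p=(x,u(x))$ with $x\in B^n_{R/2}$, and put $s=(4/R+K)^{-1}$. Then $\overline{B^n_s(x)}\subset B^n_R$ and $Ks\le1$. Rescaling $B^n_s(x)$ to the unit ball and applying Proposition \ref{scale}, we get $\rho(p)\ge cs$. If $|p'-p|<cs/4$, then \eqref{holder} follows from Lemma \ref{sheet}. Otherwise it follows from $|\nu(p)-\nu(p')|\le2$.

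For an entire graph satisfying \eqref{pinch}, take $K=0$ and let $R\to\infty$ in \eqref{holder}. Then $\nu$ is constant.
\end{proof}

Corollary \ref{cor} follows from Lemma \ref{pinching} and Theorem \ref{main} with $\alpha=\frac12$.

\section{Pinched foliations and proof of Theorem \ref{foliation}}

We use the following theorem. For $n=3,4,5$ it can be proved by the $\mu$-bubble volume estimates \cite{CLa,CLMS,Maz} on which \cite{LX} builds.

\begin{theo}[\cite{dCP,FCS,Pog,CLs,CLMS,Maz,HLW}]\label{stable}
For $2\le n\le6$, every complete, connected, two-sided, stable minimal immersion $\Sigma^n\to\bR^{n+1}$ is flat.
\end{theo}

\begin{proof}[Proof of Theorem \ref{foliation}]
Since $\bR^{n+1}$ is simply connected, the foliation has a global $C^1$ unit normal $\nu$. The leaves are complete. Take $\alpha=\frac12$ in Lemma \ref{CN} and assume $\delta\le\theta$.

For $p\in\bR^{n+1}$, let $\rho(p)\in(0,\infty]$ now denote the supremum of those $r$ for which $|\nu-\nu(p)|\le\theta$ on the \emph{intrinsic} ball of radius $r$ about $p$ in its leaf. Such a ball contains a graph of slope at most $2\theta$ over the disk of radius $r/2$ in the tangent plane. If $\rho(p)=\infty$, then Lemma \ref{CN} with $r\to\infty$ shows that the leaf is a hyperplane. Disjoint hyperplanes are parallel, so it suffices to prove that $\rho\equiv\infty$ when $\delta$ is small.

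Suppose instead that there are foliations with $\delta_i\to0$ and points $z_i$ with $\rho(z_i)<\infty$. Let $d$ be the distance to the boundary of the ball with center $z_i$ and radius $i\rho(z_i)$. The supremum of $d/\rho$ over this ball is at least $i$. It is finite because $\nu$ is locally Lipschitz. Choosing a point and rescaling as in Proposition \ref{scale}, we may assume that
$$\rho(0)=1,\qquad\rho\ge\tfrac14\ \text{ on }B_{L_i},\qquad L_i\to\infty.$$

By Lemma \ref{CN}, the leaf $\Sigma_i$ through the origin is, near each of its points in $B_{L_i}$, a graph of fixed size with uniform $W^{2,q}$ and $C^{1,1/2}$ bounds. The mean curvature of these graphs tends to zero in $L^q$. By the Arzel\`a-Ascoli theorem and a diagonal argument, the pointed leaves subconverge to a complete connected immersion $f:\Sigma\to\bR^{n+1}$ with a unit normal $N$. This means that for every compact smooth domain $V\subset\Sigma$ there are immersions $f_i:V\to\Sigma_i$ with $f_i\to f$ in $C^1$ and $\nu_i\circ f_i\to N$. The limit is locally a weak solution of the minimal surface equation, so it is smooth and minimal. Since $\rho(0)=1$, the normal $N$ takes two values at distance at least $\theta$. Thus $\Sigma$ is not flat.

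We claim that $\Sigma$ is stable. Fix $V$, and choose $s_0>0$ so that $\Phi(y,s)=f(y)+sN(y)$ is an immersion of $V\times[-s_0,s_0]$. The maps $\Phi_i(y,s)=f_i(y)+sN(y)$ converge to $\Phi$ in $C^1$. So for large $i$ they are at most $k$-to-one and take values in a ball $B$, with $k$ and $B$ independent of $i$.

Let $\omega_i$ be the contraction of the Euclidean volume form with $\nu_i$. This $n$-form has comass one, it restricts to the volume form of $\Sigma_i$, and $d\omega_i$ is $\Div\nu_i$ times the Euclidean volume form. Let $\psi$ be a smooth function supported in the interior of $V$, with $|\psi|\le s_0$. Stokes' theorem for $\Phi_i^*\omega_i$, on the region between $s=0$ and $s=\psi(y)$, gives
$$\Vol(f_i|_V)\le\Vol\big((f_i+\psi N)|_V\big)+k\int_B|\Div\nu_i|.$$
The last term tends to zero by \eqref{divnu}. Hence $\Vol(f|_V)\le\Vol((f+\psi N)|_V)$ for all such $\psi$, which proves the claim. This contradicts Theorem \ref{stable}.
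\end{proof}

\section{The Harnack inequality and proof of Theorem \ref{harnack}}

In this section $u$ solves \eqref{mct} with arbitrary $\Lambda$, all constants depend only on $n$ and $\Lambda$, and $|\cdot|$ also denotes Lebesgue measure on $\bR^n$. At points where $|Du|\le1$, the eigenvalues of $(a^{ij})$ lie in $[\frac12,\Lambda]$.

\subsection{Lower bounds for superlevel sets}
The first estimate does not depend on the size of $u$ or of its gradient.

\begin{lemm}\label{density}
If $u$ is defined on $\overline{B^n_{2s}(x_0)}$, then
$$\big|\{u\ge u(x_0)-s\}\cap B^n_{2s}(x_0)\big|\ge cs^n.$$
\end{lemm}
\begin{proof}
For $y\in B^n_{s/2}(x_0)$, let $x$ maximize $u(x)+\sqrt{s^2-|x-y|^2}$ over $\overline{B^n_s(y)}$. The square root has infinite inward slope at the boundary and $u$ is $C^1$, so $x$ is an interior point. Comparison with $x_0$ gives $u(x)\ge u(x_0)-s$.

At $x$ a sphere of radius $s$ touches the graph from above. Hence
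$$y=T(x):=x-s\frac{Du}{W}(x)\qquad\text{and}\qquad\kappa_i\ge-\frac1s .$$
By \eqref{principal}, also $\kappa_i\le n\Lambda/s$. Therefore
$$0\le\det DT(x)=\prod_i(1+s\kappa_i)\le(1+n\Lambda)^n.$$
The images under $T$ of these contact points cover $B^n_{s/2}(x_0)$, and the area formula completes the proof.
\end{proof}

\begin{lemm}\label{growth}
If $u(x_0)=h>0$ and $u\le\frac32h$ on $\overline{B^n_r(x_0)}$, then
$$\big|\{u\ge h/2\}\cap B^n_r(x_0)\big|\ge cr^n.$$
\end{lemm}
\begin{proof}
If $h>r/6$, apply Lemma \ref{density} with $s=r/12$. Suppose $h\le r/6$, and put $b=16h/r^2$. For $y\in B^n_{r/4}(x_0)$, let $x$ maximize $u(x)-\frac b2|x-y|^2$ over $\overline{B^n_r(x_0)}$. The maximum is at least $h/2$. Thus $u(x)\ge h/2$ and $|x-y|\le r/\sqrt8$, so $x$ is an interior point.

It follows that $Du(x)=b(x-y)$, $|Du(x)|\le6h/r\le1$ and $D^2u(x)\le bI$. The equation then gives $D^2u(x)\ge-2n\Lambda bI$. So the map $x\mapsto x-Du(x)/b=y$ has Jacobian at most $(1+2n\Lambda)^n$ at the contact points, and we conclude as before.
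\end{proof}

\subsection{An upper bound for superlevel sets}
Let $\mathcal M^-$ be Pucci's minimal operator with ellipticity constants $\frac12$ and $\Lambda$. Suppose that $v\in C(\overline{B_2^n})$, $0\le v\le\tau$, and $\mathcal M^-(D^2v)\le0$ in $B^n_2$ in the viscosity sense. We use two standard estimates, which hold for some $\varepsilon>0$.
\begin{itemize}
\item The weak Harnack inequality \cite[Theorem 4.8]{CC}:
\begin{align}\label{WH}
|\{v\ge t\}\cap B^n_1|\le C\big(v(0)/t\big)^\varepsilon\qquad\text{for all }t>0.
\end{align}
\item The $W^{2,\varepsilon}$ estimate of Lin \cite{Lin}, in the form of \cite[Proposition 3.1]{ASS}: for all $x\in B_1^n$ outside a set of measure at most $C\tau^\varepsilon$, there is $\xi\in\bR^n$ with
\begin{align}\label{W2e}
v(z)\ge v(x)+\xi\cdot(z-x)-\tfrac14|z-x|^2\qquad\text{for all }z\in B^n_2.
\end{align}
\end{itemize}

\begin{lemm}\label{Leps}
Let $u>0$ in $B^n_4$ and $m=u(0)$. Then
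$$|\{u\ge t\}\cap B^n_1|\le C(m/t)^{\varepsilon/2}\qquad\text{for }0<t\le\tfrac12.$$
\end{lemm}
\begin{proof}
For $0<\tau\le\frac12$ and $x\in\overline{B^n_2}$, define
$$v(x)=\min\Big\{\tau,\ \min_{|y|\le3}\big(u(y)+|x-y|\big)\Big\}.$$
Then $v$ is $1$-Lipschitz, $0\le v\le\tau$ and $v(0)\le m$.

We first check that $\mathcal M^-(D^2v)\le0$. Let a $C^2$ function $\psi$ touch $v$ from below at $x\in B_2^n$. If $v(x)=\tau$, then $D^2\psi(x)\le0$. Otherwise $v(x)=u(y)+|x-y|$ for some $y$, and $|x-y|<\tau$ gives $|y|<3$. The function $z\mapsto\psi(z+x-y)-|x-y|$ then touches $u$ from below at $y$. Hence $|Du(y)|=|D\psi(x)|\le1$ and $D^2\psi(x)\le D^2u(y)$. The equation at $y$ gives $\mathcal M^-(D^2\psi(x))\le0$.

Now let $x\in B^n_1$ be a point where $v(x)<\tau$ and \eqref{W2e} holds. If $\xi\ne0$, taking $z=x+\xi/|\xi|$ gives $|\xi|\le\tau+\frac14$. So $|\xi|<1$ in any case. Write $v(x)=u(y)+|x-y|$. If $y\ne x$, the cone $z\mapsto u(y)+|z-y|$ is smooth at $x$ and touches $v$ from above there, which forces $|\xi|=1$. Therefore $y=x$ and $u(x)=v(x)<\tau$. Together with \eqref{WH}, this proves
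$$|\{u\ge\tau\}\cap B^n_1|\le C(m/\tau)^\varepsilon+C\tau^\varepsilon .$$

The lemma is trivial for $t\le m$. For $t>m$, take $\tau=\min\{t,\sqrt m\}$. Then $\{u\ge t\}\subset\{u\ge\tau\}$, and both $m/\tau$ and $\tau$ are at most $(m/t)^{1/2}$.
\end{proof}

\subsection{The Harnack inequality and the Liouville theorem}

\begin{proof}[Proof of Theorem \ref{harnack}]
By scaling we may assume $R=4$, so that $m=u(0)\le4c_0$. Suppose that $u(x_0)\ge\frac12$ for some $|x_0|\le\frac12$. Lemma \ref{density} with $s=\frac14$ gives $|\{u\ge\frac14\}\cap B^n_1|\ge c$. This contradicts Lemma \ref{Leps} if $c_0$ is small. Hence $u<\frac12$ on $\overline{B^n_{1/2}}$.

Put $\beta=2n/\varepsilon$, and let $x_0$ maximize $(\frac12-|x|)^\beta u(x)$ over $\overline{B^n_{1/2}}$. Write $d=\frac12-|x_0|$ and $h=u(x_0)$, and define $\gamma\in(0,1)$ by $(1-\gamma)^{-\beta}=\frac32$. Then $u\le\frac32h$ on $\overline{B^n_{\gamma d}(x_0)}$. Lemmas \ref{growth} and \ref{Leps} give
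$$c(\gamma d)^n\le|\{u\ge h/2\}\cap B^n_1|\le C(m/h)^{\varepsilon/2}.$$
Thus $d^\beta h\le Cm$, and by the choice of $x_0$ we obtain $u\le Cm$ on $B^n_{1/4}$.

Finally, let $u$ be an entire solution bounded on one side by an affine function $\ell$. Replacing $u$ by $-u$ if necessary, assume $\tilde u=u-\ell\ge0$. The metrics $\delta_{ij}+u_iu_j$ and $\delta_{ij}+\tilde u_i\tilde u_j$ agree up to the factor $\mu=2+2|D\ell|^2$. So $\tilde u$ solves an equation of the form \eqref{mct} with ellipticity ratio $\mu^2\Lambda$. After subtracting a constant, $\inf\tilde u=0$. Given $\sigma>0$, choose $x_0$ with $\tilde u(x_0)<\sigma$, and apply the first part to $\tilde u+\sigma$ on $B^n_R(x_0)$. Letting $R\to\infty$ gives $\sup\tilde u\le2C\sigma$. Since $\sigma$ is arbitrary, $\tilde u\equiv0$.
\end{proof}

\end{document}
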